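# Failure of Weak Continuity for Smooth Wave Maps in 3+1 Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study whether the wave map system survives weak convergence in the energy space. Freire, Müller and Struwe proved that it does in two space dimensions, for every closed target. We prove that it does not in three, even for smooth solutions. We construct a closed Riemannian manifold and a sequence of smooth global wave maps on $\mathbb R\times\mathbb T^3$, with bounded energy, whose weak limit is smooth and satisfies the equation at no point (Theorem 6.1). The same holds in every higher dimension. As applications, the solution map is weakly discontinuous at a smooth datum, and the target metrics for which weak continuity fails are $C^0$-dense on every closed manifold of large dimension.

## 1. Introduction

This paper concerns the weak continuity of the wave map system
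$$\Box u^a+\Gamma^a_{bc}(u)\,\partial^\alpha u^b\partial_\alpha u^c=0 \tag{1.1}$$
for maps from a flat $(1+d)$-dimensional space-time into a closed Riemannian manifold $(N,g)$. Smooth solutions conserve the energy $\frac12\int(|\partial_tu|_g^2+|\nabla u|_g^2)\,dx$. The question is whether a weak limit of smooth solutions with bounded energy is again a solution.

Such questions belong to the theory of compensated compactness of Murat [16] and Tartar [20]. Chen and Li [4] extended that theory to semi-Riemannian manifolds and proved the $L^p$ weak continuity of the Cartan structural system for $p>2$. They also treated wave systems with the null condition in $3+1$ dimensions, under an additional compactness hypothesis in $H^{-1}$, and they proposed the study of further geometric equations. System (1.1) is the basic geometric system with the null condition. It is weakly continuous when $du$ is bounded in $L^p$ with $p>2$ (Proposition 7.1). The conserved energy, however, gives only $p=2$.

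At $p=2$, two kinds of positive results are known. For spheres and homogeneous targets, conservation laws give weak continuity in every dimension; see Shatah [18] and Freire [8]. For arbitrary closed targets, Freire, Müller and Struwe [9, 10] proved weak continuity when $d=2$, which led to global weak solutions in that dimension [15]. For general targets and $d\ge3$, to our knowledge, the question has remained open. See Geng–Wang [11] for the related existence problem and Hélein [12] for the elliptic analogue. The examples of Ding–Li–Li [7] and Li–Wang [14] show that limits of stationary harmonic maps can lose stationarity, but those limits still satisfy the Euler–Lagrange equation.

We answer the question in the negative (Theorem 6.1):

> *There is a smooth Riemannian metric on a torus $N$, and a sequence of smooth wave maps $\mathbb R\times\mathbb T^3\to N$ with bounded energy, which converges weakly to a smooth map that is not a wave map.*

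Thus the null condition, smoothness and exact conservation of energy and momentum together do not imply weak continuity in $3+1$ dimensions.

The defect arises like the "strange term" of Cioranescu and Murat [5]. We place $k^3$ lumps of size $k^{-3}$ on a lattice, each with energy of order $k^{-3}$ and a Coulomb tail. The difficulty is that each lump must survive for $k^3$ times its own crossing time. By the Pohozaev identity, there is no nonconstant smooth harmonic map of finite energy on $\mathbb R^3$. Thin tubes can guide waves for a long time, but their capacity tends to zero, so they cannot carry the tail.

Our lump combines the two objects. A static field carries the tail and has six conical points, at which it exerts nonzero forces. Three thin closed loops carry fast waves and pass through these points. The straight part of each loop is a strut that holds two opposite points apart. The curved part has the stress tensor of dust at rest, and is therefore in equilibrium whatever its shape. The target metric is constructed together with the maps, using the fact that the Euler–Lagrange operator is linear in the metric. No stability analysis is needed.

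Several ingredients have precedents. The relation between harmonicity and conservation of stress is due to Baird and Eells [1]. Tao [19] built nonlinearities to fit a prescribed stress tensor, and Jiang, Li and Yu [13] built target metrics for which a given graph is harmonic. Point singularities joined by strings appear in the relaxed energy of Bethuel, Brezis and Coron [2]. Loops supported by currents are the vortons of the physics literature [6, 21].

In §2 we collect the identities used to construct metrics. The static field is built in §3 and the loops in §4, and they are joined in §5. The main theorem is proved in §6, and §7 contains applications. Two elementary lemmas are proved in the Appendix.

## 2. The Wave Map Operator as a Function of the Target Metric

### 2.1. Basic identities

Write $\eta=-dt^2+|dx|^2$, $\Box=-\partial_t^2+\Delta$, $\langle a,b\rangle=\partial^\alpha a\,\partial_\alpha b$, and $\mathbb T=\mathbb R/\mathbb Z$.

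**Convention 2.1.** Boldface letters denote functions on the target. The same letter in lightface denotes the composition with the map $u$. An *image point* is a point of the image of $u$.

For any symmetric $2$-tensor $g$ on the target, definite or not, define a $1$-form along $u$ by
$$E(g)=E_u(g)=\Big(\partial^\alpha\big(g_{ab}(u)\partial_\alpha u^b\big)-\tfrac12\partial_ag_{bc}(u)\langle u^b,u^c\rangle\Big)d\mathbf u^a .$$
If $g$ is Riemannian, (1.1) is the equation $E(g)=0$. For a symmetric tensor $h$ on space-time, put $T(h)=h-\frac12(\operatorname{tr}_\eta h)\eta$.

**Lemma 2.2.** *The following identities hold, and all of them are local.*

1. *$E_u(g)$ is linear in $g$, and $E_u(F^*g')=F^*E_{F\circ u}(g')$ for every smooth map $F$ between targets.*
2. *$u^*E(g)=\operatorname{div}T(u^*g)$.*
3. *If $g$ is invariant under the flow of $Y$, then $E(g)(Y)=\operatorname{div}u^*(g(Y,\cdot))$.*
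4. *If $\alpha$ is a $1$-form with $u^*\alpha=0$, then $E(\mathbf f\alpha^2)=0$ for every $\mathbf f$. If $\alpha$ is also closed, then $E(\alpha\otimes\beta+\beta\otimes\alpha)=(\operatorname{div}u^*\beta)\,\alpha$ for every $1$-form $\beta$.*
5. *If $\boldsymbol\Phi\circ u=0$, then $E(2\boldsymbol\Phi\,d\mathbf a^2)=-\langle a,a\rangle\,d\boldsymbol\Phi$.*

If $h$ is purely spatial and independent of $t$, then $\operatorname{div}T(h)$ is the Euclidean divergence of
$$S(h)=h-\tfrac12(\operatorname{tr}h)I .$$
The map $S$ is invertible on symmetric $3\times3$ matrices, with $h=S-(\operatorname{tr}S)I$.

The *resultant* and *torque* of a vector field $f$ are $\int f$ and $\int(x_if_j-x_jf_i)$.

**Lemma 2.3.** *Let $K$ be a compact subset of an open ball $B\subset\mathbb R^n$.*

1. *A smooth function supported in $K$, with zero integral, is the divergence of a smooth vector field.*
2. *A smooth vector field supported in $K$, with zero resultant and torque, is the divergence of a smooth symmetric matrix field.*

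*The solutions are supported in a fixed compact subset of $B$, and depend linearly and continuously on the data in $C^\infty$.*

### 2.2. Charts

Suppose that, in a region of space-time, a list $\mathbf q$ of target functions satisfies $q=\iota\circ\Psi$, where $\iota$ is an embedding of a manifold $X$. Let $\pi$ be a smooth left inverse of $\iota$, defined near $\iota(X)$. We call $\boldsymbol\pi=\pi(\mathbf q)$ a *chart*. If $\iota_k\to\iota_0$ in $C^\infty$, the left inverses $(\pi_0\circ\iota_k)^{-1}\circ\pi_0$ converge in $C^\infty$ on a fixed neighbourhood of the image of any compact subset of $X$.

Let $\xi=\xi_a\,d\mathbf q^a$ have coefficients in $C_c^\infty(X)$, and put
$$\boldsymbol\Phi_\xi=\xi_a(\boldsymbol\pi)\big(\mathbf q^a-\iota^a(\boldsymbol\pi)\big).$$
Circle-valued entries of $\mathbf q$ will be fixed by $\iota\circ\pi$, so they do not contribute. Since $\boldsymbol\Phi_\xi\circ u=0$, Lemma 2.2(5) gives
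$$E\big(2\boldsymbol\Phi_\xi\,d\mathbf a^2\big)=-\langle a,a\rangle\,\big(\xi-\boldsymbol\pi^*\iota^*\xi\big). \tag{2.1}$$
Thus the part of an error that is normal to $\iota(X)$ can be removed by a tensor that vanishes at all image points.

**Convention 2.4.** A tensor built from a chart will have coefficients supported over a compact set $K\subset X$. We multiply it by a cutoff equal to $1$ near $\iota(K)$ and supported in a small neighbourhood of $\iota(K)$, and extend it by zero. For each chart we check that this neighbourhood contains no value of $q$ taken outside the region of the chart. Then $E$ is as computed in the chart, and vanishes elsewhere.

A *profile* is a smooth positive radial function $\varphi$ with $\varphi'(r)<0$ for $r>0$ and $\varphi''(0)<0$. For a profile, both $(\varphi,\nabla\varphi)$ and $(\nabla(1/\varphi),\varphi)$ are embeddings: $\varphi$ determines the radius, and the gradient determines the direction.

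### 2.3. The cell

Let $k$ be a large integer, and set
$$\varepsilon=\frac1{2\pi k},\qquad \ell=k^2 .$$
Until §6, space-time is $\mathbb R\times(\mathbb R^3/\ell\mathbb Z^3)$, and $x$ ranges over the cell $[-\ell/2,\ell/2]^3$.

A family indexed by $k$ is *bounded* if each derivative is bounded on compact sets, uniformly in $k$. It is *negligible* if each derivative is $O(k^{-n})$ for all $n$, uniformly on space-time or on compact subsets of the target. We write $\equiv$ for equality up to a negligible term.

Let $\mathcal P$ consist of the six points on the coordinate axes at distance $6$ from the origin, and put $\hat p=p/6$. For each of the three pairs $\{p,-p\}$, fix a smooth simple closed plane curve $\gamma$ of integer length $L$, parametrized by arclength, with $\gamma(s)=s\hat p$ for $|s|\le8$. Different loops may cross, since they will use different target variables. Fix $M\ge10$ such that the loops lie in $B_{M-1}$.

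The target is $\mathbb T\times\mathbb R^{64}$, with coordinates $\boldsymbol\theta$ and
$$\mathbf U=\big(\boldsymbol\zeta,(\mathbf V_p)_p,(\mathbf W_\gamma)_\gamma\big)\in\mathbb R^4\times(\mathbb R^4)^6\times(\mathbb C^6)^3 .$$
We write $\boldsymbol\psi$ for the first component of $\boldsymbol\zeta$, and $\mathbf V_p=(\mathbf v_p,\boldsymbol\rho_p)\in\mathbb R^3\times\mathbb R$. The map is $u=(\theta,U)$, with $\theta=k^{-3}t$. The components of $U$ are defined in §3 and §4.

## 3. A Static Field with Six Conical Points

Fix a profile $\psi_0$ on $\mathbb R^3$ equal to $1/|x|$ for $|x|\ge1$. Put
$$\zeta_0=(\psi_0,\nabla\psi_0),\qquad V=(v,\rho)=\big(\nabla(1/\psi_0),\psi_0\big).$$
Then $V(z)=(z/|z|,1/|z|)$ for $|z|\ge1$.

Let $|x|^{-1}+H(x)$ be the mean-zero Green function of $\mathbb T^3$, whose Laplacian is $4\pi$ away from the origin. The function $H$ is smooth near $[-\frac12,\frac12]^3$ and even in each variable.

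Choose cutoffs with values in $[0,1]$: $\chi_\infty$ is $0$ on $[0,M]$ and $1$ on $[M+1,\infty)$, while $\chi_0$ is $1$ on $[0,2]$ and $0$ on $[3,\infty)$. With $r_p=|x-p|$, $\omega_p=(x-p)/r_p$ and $z_p=(x-p)/\varepsilon$, define
$$\psi=\psi_0+\chi_\infty(|x|)\,\ell^{-1}H(x/\ell),\qquad \zeta=(\psi,\nabla\psi),\qquad V_p=\chi_0(r_p)V(z_p).$$
These fields are smooth and periodic, and
$$\Delta\zeta=(4\pi\ell^{-3},0)\quad\text{outside }B_{M+1}. \tag{3.1}$$

On $B_{M+4}$ we have $\zeta\to\zeta_0$ in $C^\infty$. This gives a bounded chart $\mathbf x(\boldsymbol\zeta)$ with $\mathbf x\circ u=x$. Likewise, $V|_{B_4}$ gives a chart $\mathbf z_p(\mathbf V_p)$. Convention 2.4 applies because $\psi\le(M+4)^{-1}+O(\ell^{-1})$ outside $B_{M+4}$, and $\rho_p\le\frac14$ where $|z_p|\ge4$.

Fix $C_0>8\pi\max\psi_0+2$. The next proposition solves the equation for these fields, except for a force concentrated at each point of $\mathcal P$.

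**Proposition 3.1.** *There are a constant $\mu$ and smooth functions $\Xi_p:\mathbb R^3\to\mathbb R^4$ supported in $\overline B_1$, all independent of $k$, and a bounded family $g^{\rm st}$ in the variables $(\boldsymbol\theta,\boldsymbol\zeta,(\mathbf V_p))$, such that:*

1. *$E(g^{\rm st})=\varepsilon^{-2}\sum_p\Xi_p(z_p)\cdot d\mathbf V_p$.*
2. *The vector field $\Xi_p\cdot\nabla V$ has resultant $\mu\hat p$ and zero torque.*
3. *At image points, $g^{\rm st}$ is uniformly positive definite in these variables.*
4. *On a fixed neighbourhood of $\{\boldsymbol\zeta=0,\ \mathbf V_p=0\ \forall p\}$, it equals $(C_0-8\pi\boldsymbol\psi)d\boldsymbol\theta^2+|d\boldsymbol\zeta|^2+\sum_p|d\mathbf V_p|^2$.*

**Proof.** We proceed in four steps.

**1.** We first balance the force of $\zeta_0$ by lines of tension ending on $\mathcal P$. Let $h_0=|d\zeta_0|^2>0$ and
$$f_0=\operatorname{div}S(h_0)=\Delta\zeta_0\cdot\nabla\zeta_0 .$$
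This is a radial vector field supported in $\overline B_1$. Choose a smooth radial function $\lambda\ge2|f_0|$ supported in $\overline B_{3/2}$, and set
$$\lambda_p=\frac\lambda6+\frac{p\cdot(\lambda x+f_0)}{72}\ \ge0 .$$
Since $\sum_pp=0$ and $\sum_pp\otimes p=72I$, we have $\sum_p\lambda_p(x-p)=-f_0$. Define
$$F_p(p+r\omega)=\int_r^\infty\lambda_p(p+r'\omega)\,r'^3\,dr'\ \ge0 .$$
For any function $F$, and away from $p$,
$$S(F|d\omega_p|^2)=-Fr_p^{-2}\,\omega_p\otimes\omega_p,\qquad \operatorname{div}S(F|d\omega_p|^2)=-r_p^{-2}(\partial_{r_p}F)\,\omega_p . \tag{3.2}$$
Therefore
$$\sum_p\operatorname{div}S(F_p|d\omega_p|^2)=-f_0\quad\text{away from }\mathcal P. \tag{3.3}$$

The function $F_p$ is supported in the convex hull of $p$ and $\overline B_{3/2}$. This set has distance more than $4$ from the other points of $\mathcal P$. For $r_p\le4$ we have $F_p=F_p^0(\omega_p)$, with $F_p^0$ smooth on $S^2$. By symmetry there is a single constant $\mu$ such that
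$$\int_{S^2}F^0_p\,\omega\,d\omega=\int\lambda_p(x)(x-p)\,dx=-\mu\hat p . \tag{3.4}$$

**2.** Let $\delta>0$ be a small constant, fixed in Step 4. Choose a Riemannian metric $G_p$ on $\mathbb R^4$ that is Euclidean near $\{\mathbf v=0\}$ and, near $\{|\mathbf v|=1\}$, equals
$$\big(F_p^0(\boldsymbol\omega)+\delta\big)|d\boldsymbol\omega|^2+(d|\mathbf v|)^2+d\boldsymbol\rho^2,\qquad \boldsymbol\omega=\mathbf v/|\mathbf v| .$$
Write $E_V(G_p)=\Xi_p\cdot d\mathbf V$.

For $|z|\ge1$, the function $\rho$ is harmonic and $|v|$ is constant. The map $z/|z|$ is a submersion onto $S^2$, so Lemma 2.2(2) and (3.2) show that it is harmonic for $(F_p^0+\delta)|d\boldsymbol\omega|^2$. Hence $\Xi_p$ is supported in $\overline B_1$.

Moreover $\Xi_p\cdot\nabla V=\operatorname{div}S(V^*G_p)$, and on the unit sphere
$$S(V^*G_p)\,\omega=\big(\tfrac12-\delta-F_p^0\big)\omega .$$
The divergence theorem and (3.4) give assertion (2).

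**3.** Outside the balls $\{r_p<\varepsilon\}$, consider
$$\bar h=|d\zeta|^2+\sum_p\Big(\big(F_p+\delta\chi_0(r_p)\big)|d\omega_p|^2+d\rho_p^2\Big).$$
By (3.3), $\operatorname{div}S(\bar h)-4\pi\ell^{-3}\nabla\psi=f$ there, where
$$f=\big(\Delta\zeta\cdot\nabla\zeta-f_0-4\pi\ell^{-3}\nabla\psi\big)+\sum_p 1_{\{r_p>1\}}\operatorname{div}S\big(\delta\chi_0(r_p)|d\omega_p|^2+d\rho_p^2\big).$$
The $p$-th term of the sum is supported in $\{2\le r_p\le3\}$, so $f$ is smooth on the whole cell. By (3.1) it is supported in $\overline B_{M+1}$, and it is $O(\delta)+o(1)$ in every $C^n$. It is equivariant under the three coordinate reflections, so its resultant and torque vanish.

Lemma 2.3 gives $h'$, supported in $B_{M+2}$ and of size $O(\delta)+o(1)$, with $\operatorname{div}S(h')=-f$. The tensor
$$h''=\bar h-|d\zeta|^2-\sum_pV_p^*G_p$$
vanishes where $\varepsilon\le r_p\le2$. Extended by zero into the small balls, it is a bounded family supported in $B_{10}$. Set
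$$\tilde g=(C_0-8\pi\boldsymbol\psi)d\boldsymbol\theta^2+|d\boldsymbol\zeta|^2+\sum_pG_p+\mathbf x^*(h'+h'').$$

Since $\psi$ is static and $\langle\theta,\theta\rangle=-\ell^{-3}$, the first term contributes $-4\pi\ell^{-3}d\boldsymbol\psi$ to $E(\tilde g)$. Using (3.1), we obtain
$$E(\tilde g)=\varepsilon^{-2}\sum_p\Xi_p(z_p)\cdot d\mathbf V_p+\xi,\qquad \xi=\xi_0\cdot d\boldsymbol\zeta+\sum_p\xi_p\cdot d\mathbf V_p .$$
Here $\xi_0$ and $\xi_p$ are bounded families of functions of $x$, supported in $B_{M+2}$ and in $\{2\le r_p\le3\}$ respectively.

Both outside and inside the small balls, $u^*\xi=f+\operatorname{div}S(h')=0$. Apply (2.1) with $\mathbf q=(\boldsymbol\zeta,(\mathbf V_p))$ and $\boldsymbol\pi=\mathbf x$. Adding $2\boldsymbol\Phi_\xi\,d\mathbf x_1^2$ then removes $\xi$. This tensor is bounded, because $V_p(\mathbf x)$ enters it only where $r_p\ge2$.

**4.** Fix $\delta$ so small that, for large $k$, we have $|\mathbf x^*h'|\le\frac12|d\boldsymbol\zeta|^2$ at image points and $|d\zeta|^2+h'\ge\frac12h_0$ on $\overline B_{M+2}$. Then $\tilde g$ is uniformly positive over the balls $\{r_p\le2\}$ and outside $B_{M+2}$.

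Let $K$ be the closure of the remaining region. Over $K$, the $\boldsymbol\theta$-direction is positive and orthogonal to the others. In the other variables, $\tilde g$ restricts to $\bar h+h'\ge\frac12h_0$ on the tangent space of the image. This tangent space is the kernel of
$$\big|d(\boldsymbol\zeta-\zeta(\mathbf x))\big|^2+\sum_p\big|d(\mathbf V_p-V_p(\mathbf x))\big|^2 .$$
Add a large fixed multiple of this form, times a nonnegative cutoff in $\mathbf x$ equal to $1$ on $K$ and supported in $B_{M+3}\cap\bigcap_p\{r_p>1\}$. This gives uniform positivity, and by Lemma 2.2(4) it does not change $E$.

The resulting tensor is $g^{\rm st}$. Every tensor built from $\mathbf x$ vanishes near $\{\boldsymbol\psi=0\}$, so (4) holds. ∎

## 4. Loops Carrying Fast Waves

Fix one loop $\gamma$, and write $W=W_\gamma$.

### 4.1. The guided wave

Let $(e,n_1,n_2)$ be the orthonormal frame along $\gamma$ with $e=\gamma'$, $e'=\kappa n_1$, $n_1'=-\kappa e$ and $n_2'=0$. In a tube of small fixed radius $r_0<1$, use the coordinates
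$$x=\gamma(s)+\varepsilon(y_1n_1+y_2n_2).$$
Put $D=\varepsilon\partial_s$, $\partial_i=\partial_{y_i}$ and $J=1-\varepsilon\kappa y_1$. Then $|dx|^2=J^2ds^2+\varepsilon^2|dy|^2$, and
$$\operatorname{div}(a_0e+a_in_i)=(\varepsilon J)^{-1}\big(Da_0+\partial_i(Ja_i)\big). \tag{4.1}$$

Let $\mathscr S$ be the class of families supported in $\{\varepsilon|y|\le r_0/2\}$ that have the form
$$a^0(y)+\varepsilon a^1(s,y),$$
where $a^0$ is a fixed Schwartz function and $a^1$ is bounded in $C^\infty(\mathbb R/L\mathbb Z;\mathcal S(\mathbb R^2))$. This class is stable under products, under $D$ and $\partial_i$, and under multiplication by $y_i$ and $J^{\pm1}$. In this section, negligibility includes all polynomial weights in $y$.

With $\sigma=s/\varepsilon$ and $\tau=t/\varepsilon$, we set
$$W=(W^+,W^-),\qquad W^\pm=e^{i(2\sigma\pm\tau)}w(s,y),\qquad w\in\mathbb C^3 .$$
This is well defined because $L$ is an integer. We have $\varepsilon^2\Box W^\pm=e^{i(2\sigma\pm\tau)}P_\varepsilon w$, where
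$$P_\varepsilon=\big(J^{-1}(D+2i)\big)^2+J^{-1}\partial_iJ\partial_i+1\ \sim\ \sum_{n\ge0}\varepsilon^nP_n,\qquad P_0=\Delta_y-3 .$$
The $P_n$ are differential operators with coefficients polynomial in $y$, and $P_0$ is invertible on $\mathcal S(\mathbb R^2)$.

Let $\varphi$ be a profile on $\mathbb R^2$ equal to the Bessel function $K_0(\sqrt3|y|)$ for $|y|\ge1$. Define
$$w_0=(\varphi,\nabla\varphi),\qquad w_n=-P_0^{-1}\sum_{m<n}P_{n-m}w_m\quad(n\ge1).$$
Take a Borel sum of $\sum\varepsilon^nw_n$ and multiply it by a cutoff in $\varepsilon y$. This gives $w\in\mathscr S$, with leading term $w_0$, such that
$$P_\varepsilon w\equiv P_0w_0,\qquad \operatorname{supp}P_0w_0\subset\{|y|\le1\}. \tag{4.2}$$
We extend $W$ by zero outside the tube.

Let $X$ be the five-dimensional manifold with coordinates $(s,y,\vartheta_+,\vartheta_-)$, where $\vartheta_\pm\in\mathbb R/2\pi\mathbb Z$. Then $(s,W)=\iota\circ\Psi$, with
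$$\Psi=(s,y,2\sigma+\tau,2\sigma-\tau),\qquad \iota=(s,e^{i\vartheta_+}w,e^{i\vartheta_-}w).$$
On $\{|y|\le4\}$, the maps $\iota$ converge in $C^\infty$ to an embedding, because $\varphi$ is a profile.

The coordinate $s$ is a target function $\mathbf s$, through the chart $\mathbf x$. Taking left inverses for each fixed $s$, we obtain a bounded chart $\boldsymbol\pi=(\mathbf s,\mathbf y,\boldsymbol\vartheta_\pm)$. Convention 2.4 applies, because the first component of $W^+$ has modulus $\varphi(y)+O(\varepsilon)$. The cutoff in that convention includes a factor in $\boldsymbol\zeta$, equal to $1$ near $\zeta(\gamma)$, which confines $\mathbf x$ to the tube.

On $X$, and hence on the target, put
$$d\boldsymbol\sigma=\tfrac14(d\boldsymbol\vartheta_++d\boldsymbol\vartheta_-),\qquad d\boldsymbol\tau=\tfrac12(d\boldsymbol\vartheta_+-d\boldsymbol\vartheta_-),\qquad \nu=d\mathbf s-\varepsilon\,d\boldsymbol\sigma .$$
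The closed form $\nu$ spans the kernel of $\Psi^*$. Let $\partial_\sigma$ be dual to $d\boldsymbol\sigma$ in the coframe $(d\mathbf s,d\mathbf y,d\boldsymbol\sigma,d\boldsymbol\tau)$, so that $\nu(\partial_\sigma)=-\varepsilon$.

### 4.2. Equilibrium of the loop

The first lemma supplies a compactly supported nonnegative tensor that can be added to the metric at no cost.

**Lemma 4.1.** *For every smooth $\varrho$ supported in $\{|y|<3\}$, the tensor*
$$g^{\rm dust}=\varrho(\mathbf y)\,\mathbf J^{-1}\big(d\boldsymbol\tau^2+\mathbf J^2d\boldsymbol\sigma^2+|d\mathbf y|^2\big)$$
*satisfies $E(g^{\rm dust})=0$.*

**Proof.** Its pullback is $\varepsilon^{-2}\varrho J^{-1}(dt^2+|dx|^2)$. The corresponding stress tensor is $2\varepsilon^{-2}\varrho J^{-1}dt^2$, which is divergence free. Hence $E_\Psi(g^{\rm dust})$ is a multiple of $\nu$. By Lemma 2.2(3) and (4.1), its value on $\partial_\sigma$ is $\varepsilon^{-1}\operatorname{div}(\varrho(y)e)=0$. So it vanishes, and Lemma 2.2(1) concludes the proof. ∎

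**Proposition 4.2.** *There is a bounded family $g^\gamma$, built from $\boldsymbol\pi$ and supported over $\{|y|\le2\}$, such that*
$$E\big(|d\mathbf W|^2+g^\gamma\big)\equiv0 .$$
*At image points, $|g^\gamma|\le C\,(d\boldsymbol\sigma^2+|d\mathbf y|^2+\nu^2)$.*

**Proof.** There are four steps. All corrections are supported in a fixed compact subset of $\{|y|<2\}$, and all integrals are taken in $y$. When the moments of an error are only negligible, we remove them by fixed bump functions with negligible coefficients before applying Lemma 2.3.

**1.** The mixed space-time components of $|dW^+|^2$ and $|dW^-|^2$ cancel. Thus $T(|dW|^2)$ is independent of $t$ and has no mixed components. Denote its $(e,e)$, $(e,n_i)$ and $(n_i,n_j)$ components by $\varepsilon^{-2}a$, $\varepsilon^{-2}b_i$ and $\varepsilon^{-2}c_{ij}$. Then $a,b_i,c_{ij}\in\mathscr S$.

Apply (4.1) to the rows of this tensor, using $e'=\kappa n_1$ and $n_1'=-\kappa e$. The divergence vanishes exactly when
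$$J\,Da+\partial_i(J^2b_i)=0, \tag{4.3}$$
$$Db_j+\varepsilon\kappa a\,\delta_{1j}+\partial_i(Jc_{ij})=0 . \tag{4.4}$$
By (4.2), these equations hold for $|y|\ge1$ up to negligible errors.

**2.** We modify $a,b,c$ in the core, staying within $\mathscr S$, so that (4.3) and (4.4) hold everywhere up to negligible errors.

First subtract bump functions from $a$ so that
$$\int a=\int y_1a=\int y_2a=0 .$$
Then $\int J\,Da=0$, so the error in (4.3) has zero integral. Lemma 2.3(1) removes it by a change of $J^2b$.

Next add to $b$ a multiple, depending on $s$, of $J^{-2}\nabla^\perp\chi$, where $\chi$ is a fixed bump function with $\int\chi\ne0$. This preserves (4.3), and we choose the multiple so that
$$\int(y_1b_2-y_2b_1)=0 .$$
Test (4.3) against $y_1/J$ and $y_2/J$. Since $J^2\nabla(y_1/J)=(1,0)$ and $J^2\nabla(y_2/J)=(\varepsilon\kappa y_2,J)$, we get
$$\int b_1\equiv0,\qquad \int b_2\equiv\varepsilon\kappa\int(y_1b_2-y_2b_1)=0 .$$
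Consequently the error in (4.4) has negligible resultant and torque. Lemma 2.3(2) removes it by a symmetric change of $Jc$.

**3.** Write the total change of the spatial stress as $S(h)$. In $h$, replace the covector $e$ by $\varepsilon\mathbf J\,d\boldsymbol\sigma$ and the covector $n_i$ by $\varepsilon\,d\mathbf y_i$. This gives a tensor $Q$ on $X$, with coefficients in $\mathscr S$, such that $\Psi^*Q=h$. Put
$$\bar Q=\iota^*|d\mathbf W|^2+Q .$$

The coefficients of $\varepsilon^2E_\Psi(\bar Q)$ are bounded functions of $(s,y)$, and are negligible outside the core. By Step 2 and Lemma 2.2(2), the pullback of this form is negligible. Therefore
$$E_\Psi(\bar Q)\equiv\varepsilon^{-2}J^{-1}A\,\nu$$
for a bounded family $A(s,y)$ supported in the core.

The tensor $\bar Q$ is invariant under $\partial_\sigma$. Its Noether current is independent of $t$, and has spatial part $\varepsilon^{-1}(j_0e+j_in_i)$ with $j_0,j_i\in\mathscr S$. By Lemma 2.2(3) and (4.1),
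$$-\varepsilon A\equiv Dj_0+\partial_i(Jj_i).$$
The leading term of $j_0$ does not depend on $s$. Hence $\int j_0=\text{const}+\varepsilon\,m_0(s)$ with $m_0$ bounded, and so $\int A\equiv-Dm_0$.

Take $\beta_0=m_0(s)\chi(y)$, where now $\int\chi=1$. Lemma 2.3(1) gives bounded $\beta_1,\beta_2$ with
$$D\beta_0+\partial_i(J\beta_i)\equiv-A .$$
Set $\beta=\beta_0\mathbf J\,d\boldsymbol\sigma+\beta_i\,d\mathbf y_i$ and $Q'=Q+\nu\otimes\beta+\beta\otimes\nu$. Lemma 2.2(4) now yields
$$E_\Psi\big(\iota^*|d\mathbf W|^2+Q'\big)\equiv0 . \tag{4.5}$$

**4.** By (4.2) and Lemma 2.2(1),
$$E\big(|d\mathbf W|^2+\boldsymbol\pi^*Q'\big)\equiv\varepsilon^{-2}\xi\circ\Psi,$$
where
$$\xi=\operatorname{Re}\sum_\pm e^{-i\vartheta_\pm}P_0w_0\cdot d\mathbf W^\pm+\varepsilon^2\boldsymbol\pi^*E_\Psi(Q').$$
As a combination of $d\mathbf s$ and $d\mathbf W$, the form $\xi$ has bounded coefficients on $X$, supported in the core. The coefficients of $\iota^*\xi$ depend only on $(s,y)$, so (4.5) gives $\iota^*\xi\equiv0$ on all of $X$.

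Since $\langle y_1,y_1\rangle=\varepsilon^{-2}$, formula (2.1) shows that
$$g^\gamma=\boldsymbol\pi^*Q'+2\boldsymbol\Phi_\xi\,d\mathbf y_1^2$$
has the required properties. ∎

## 5. The Cell Problem

We now use the straight part of each loop to cancel the point forces of Proposition 3.1.

**Theorem 5.1.** *There is a bounded family $g_k$ on $\mathbb T\times\mathbb R^{64}$ such that, for $u=(k^{-3}t,U)$:*

1. *$E(g_k)$ is negligible.*
2. *$g_k$ is uniformly positive definite at image points.*
3. *On a fixed neighbourhood of $\{\mathbf U=0\}$, $g_k=(C_0-8\pi\boldsymbol\psi)d\boldsymbol\theta^2+|d\mathbf U|^2$.*

*Moreover, $U$ has period $1/k$ in time, its derivatives of order $n$ are $O(k^n)$, and for all $t$,*
$$|U|\le\frac C{1+|x|},\qquad \int_{\rm cell}\big(|\partial_tU|^2+|\nabla U|^2\big)\,dx\le C . \tag{5.1}$$

**Proof.** The statements about $U$ follow from its definition. For the energy bound, we use $|\nabla\zeta|\le C(1+|x|)^{-2}$, $|\nabla V_p|\le C(\varepsilon+r_p)^{-1}1_{\{r_p\le3\}}$ and $|dW_\gamma|\le C\varepsilon^{-1}(1+|y|)^{-2}$, together with $dx=\varepsilon^2J\,ds\,dy$ in each tube.

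To construct $g_k$, start from
$$g^{\rm st}+\sum_\gamma\big(|d\mathbf W_\gamma|^2+g^\gamma\big).$$
For each loop, with marked points $\pm p$, we add three further terms.

**1.** *The strut.* Choose a smooth $\chi_1$ equal to $1$ on $(-\infty,-\frac12]$ and to $0$ on $[\frac12,\infty)$. Choose $b\in C_c^\infty((5,7))$ equal to $1$ near $6$. With $\mathbf s$ represented in $(-L/2,L/2]$, define the smooth target function
$$\boldsymbol\chi=\sum_\pm b(\pm\mathbf s)\,\chi_1(\pm\hat p\cdot\mathbf v_{\pm p})+\big(1-b(\mathbf s)-b(-\mathbf s)\big)1_{\{|\mathbf s|<6\}} .$$

If $|y|\le1$ and $\varepsilon\le|s\mp6|\le1$, then $|\hat p\cdot v_{\pm p}|\ge1/\sqrt2$. Hence, on a target neighbourhood of any image point with $|y|\le1$, the function $\boldsymbol\chi$ is identically $1$ if $|s|\le6-\varepsilon$, and identically $0$ if $|s|\ge6+\varepsilon$.

Let $m(y)$ be smooth and radial, supported in the unit disc, with $\int m=\mu$. Add the tensor
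$$g^{\rm strut}=-\boldsymbol\chi\,m(\mathbf y)\,|d\mathbf y|^2 .$$
On the straight part of the loop, $\Box y_i=0$ and $\langle y_i,y_j\rangle=\varepsilon^{-2}\delta_{ij}$. A direct computation gives
$$E(g^{\rm strut})=\varepsilon^{-2}m\,\big(d\boldsymbol\chi-(\partial_i\chi)\,d\mathbf y_i\big). \tag{5.2}$$
Thus $E(g^{\rm strut})$ is supported in the two balls $\{|z_{\pm p}|\le\frac32\}$.

**2.** *The junctions.* Consider the ball at $p$; the one at $-p$ is treated in the same way. Write $z=z_p$. There $y=z_\perp$ and $\chi=\chi_1(\hat p\cdot v(z))$.

In the variable $z$, the pullback of (5.2) is $\varepsilon^{-2}$ times the vector field $m(z_\perp)(\hat p\cdot\nabla\chi)\,\hat p$. This field has resultant $-\mu\hat p$, and its torque vanishes because $m$ is radial.

Add the error of Proposition 3.1 at $p$. The total is $\varepsilon^{-2}\xi$, where $\xi$ is a combination of $d\mathbf V_p$ and $d\mathbf y$. Its coefficients are functions of $z$, independent of $k$ and supported in $\overline B_{3/2}$.

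Use the list $\mathbf q=(\mathbf V_p,\mathbf y)$, the embedding $\iota(z)=(V(z),z_\perp)$ and the chart $\mathbf z=\mathbf z_p$. By Proposition 3.1(2), the field $\iota^*\xi$ has zero resultant and zero torque. Lemma 2.3 gives $h_p$, supported in $B_2$, with $\operatorname{div}S(h_p)=-\iota^*\xi$. By Lemma 2.2 and (2.1),
$$E\big(\mathbf z^*h_p+2\boldsymbol\Phi_\xi\,d\mathbf z_1^2\big)=-\varepsilon^{-2}\mathbf z^*\iota^*\xi-\varepsilon^{-2}(\xi-\mathbf z^*\iota^*\xi)=-\varepsilon^{-2}\xi .$$
After these tensors are added at all six points, assertion (1) holds.

**3.** *Positivity.* Take $\varrho\ge0$ in Lemma 4.1, equal to $1$ for $|y|\le2$. Take $\chi_2\ge0$ equal to $1$ on $B_2$ and supported in $B_3$. Consider
$$g^+=g^{\rm dust}+\varrho(\mathbf y)\nu^2+\sum_{\pm}\chi_2(\mathbf z_{\pm p})\Big(\big|d(\mathbf z_{\pm p})_\perp-d\mathbf y\big|^2+\big(\hat p\cdot d\mathbf z_{\pm p}-d\boldsymbol\sigma\big)^2\Big).$$
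This is a bounded nonnegative family, and $E(g^+)=0$ by Lemmas 4.1 and 2.2(4).

Up to a fixed constant, $g^+$ dominates $d\boldsymbol\sigma^2+|d\mathbf y|^2+\nu^2$ over $\{|y|\le2\}$. It also dominates $|d\mathbf z_{\pm p}|^2$ over $\{|z_{\pm p}|\le2\}$. At image points it therefore dominates $g^\gamma$, $g^{\rm strut}$ and the junction tensors.

Adding a large fixed multiple of $g^+$ for each loop gives
$$g_k\ge g^{\rm st}+\sum_\gamma|d\mathbf W_\gamma|^2\quad\text{at image points},$$
which proves (2). Every tensor built from a chart vanishes near $\{\mathbf U=0\}$, which proves (3). ∎

## 6. Failure of Weak Continuity

Convergence of maps into $N$ is understood through any smooth embedding of $N$ in a Euclidean space.

**Theorem 6.1.** *There is a $C^\infty$ Riemannian metric $g$ on $N=\mathbb T^{69}$ with the following property. For every $d\ge3$, there are $C^\infty$ maps $u_j,u_\infty:\mathbb R\times\mathbb T^d\to N$, of period $1$ in time, such that:*

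1. *Each $u_j$ is a wave map into $(N,g)$, and the energies of the $u_j$ are uniformly bounded.*
2. *$u_j\to u_\infty$ in $L^\infty_tL^2_x$, and $du_j\rightharpoonup du_\infty$ weakly-$*$ in $L^\infty_tL^2_x$.*
3. *$u_\infty$ satisfies (1.1) at no point.*

**Proof.** It suffices to treat $d=3$, since the maps can be taken independent of further variables. We use four steps.

**1.** *Rescaling.* Put $U_k(t,x)=U(k^3t,k^3x)$. This map has period $1/k$ in each space variable and period $k^{-4}$ in time, so it is defined on $\mathbb T^4$.

Add three target variables $\mathbf X\in\mathbb T^3$, and add $|d\mathbf X|^2$ to $g_k$. Write $\boldsymbol\Theta=(\boldsymbol\theta,\mathbf X)$ and
$$\tilde u_k(t,x)=\big(t,x,U_k(t,x)\big)\in\mathbb T^4\times\mathbb R^{64}.$$
The error $\xi=E_{\tilde u_k}(g_k)$ is still negligible.

There are $k^3$ cells in $\mathbb T^3$, and the rescaling multiplies the energy of each by $k^{-3}$. Hence (5.1) gives
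$$\sup_t\int_{\mathbb T^3}|dU_k|^2\,dx\le C,\qquad \sup_t\|U_k(t)\|_{L^2(\mathbb T^3)}\le Ck^{-2}. \tag{6.1}$$

**2.** *Exact solutions.* The form $f=\tilde u_k^*\xi$ is negligible. By Lemma 2.2(2) it is a divergence, so it has mean zero on $\mathbb T^4$. Let $Z^\beta$ be the mean-zero solution of $(\partial_t^2+\Delta)Z^\beta=-f^\beta$, and set
$$\Sigma^{\alpha\beta}=\partial_\alpha Z^\beta+\partial_\beta Z^\alpha-\delta_{\alpha\beta}\,\partial_\gamma Z^\gamma .$$
Then $\partial_\alpha\Sigma^{\alpha\beta}=-f^\beta$. In four dimensions $T\circ T$ is the identity. So $h=T(\Sigma)$, with indices lowered by $\eta$, is negligible and satisfies $\operatorname{div}T(h)=-f$.

Apply (2.1) with $\iota=\tilde u_k$ and $\boldsymbol\pi=\boldsymbol\Theta$. No cutoff is needed here. We obtain
$$E_{\tilde u_k}\big(g_k+\boldsymbol\Theta^*h+2\boldsymbol\Phi_\xi\,d\mathbf X_1^2\big)=0 .$$
The added tensors are negligible, because the derivatives of $U_k$ grow only polynomially in $k$. Denote the new tensor again by $g_k$. It is bounded. For some $c\in(0,1)$ it satisfies $g_k\ge cI$ on the image of $\tilde u_k$ and near $\{\mathbf U=0\}$.

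**3.** *Riemannian metrics on a closed manifold.* Let $\Upsilon$ be a smooth function on symmetric matrices, with values in $[0,1]$, equal to $1$ on $\{A\ge\frac c2I\}$ and supported in $\{A\ge\frac c4I\}$. Let $\chi_3(\mathbf U)$ be a compactly supported cutoff equal to $1$ on a ball whose interior contains all values of all $U_k$. Replace $g_k$ by
$$\chi_3\Upsilon(g_k)\,g_k+\big(1-\chi_3\Upsilon(g_k)\big)I .$$
This changes nothing near the image of $\tilde u_k$ or near $\{\mathbf U=0\}$. The new metrics are uniformly positive, bounded, and Euclidean for large $|\mathbf U|$.

Identify opposite faces of a large cube in $\mathbb R^{64}$. Then each $\tilde u_k$ is a smooth wave map into $(N_0,g_k)$, where $N_0$ is a fixed torus of dimension $68$.

Along a subsequence, $g_k\to g_\infty$ in $C^\infty$. By Theorem 5.1(3), near $\{\mathbf U=0\}$,
$$g_\infty=(C_0-8\pi\boldsymbol\psi)\,d\boldsymbol\theta^2+|d\mathbf X|^2+|d\mathbf U|^2 . \tag{6.2}$$

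**4.** *A single target.* For $j\ge2$, choose smooth functions $\phi_j:\mathbb T\to[0,1]$ with disjoint supports not containing $0$, such that $\phi_j=1$ near $2^{-j}$. Choose $k_j\to\infty$ so that
$$\|\phi_j(\mathbf r)(g_{k_j}-g_\infty)\|_{C^j(N_0\times\mathbb T)}\le2^{-j}.$$
On $N=N_0\times\mathbb T$, define
$$g=g_\infty+\sum_j\phi_j(\mathbf r)(g_{k_j}-g_\infty)+d\mathbf r^2 .$$
This is a smooth Riemannian metric. Near $\{\mathbf r=2^{-j}\}$ it is the product $g_{k_j}+d\mathbf r^2$. Hence $u_j=(\tilde u_{k_j},2^{-j})$ is a wave map into $(N,g)$.

By (6.1), assertions (1) and (2) hold with $u_\infty=(t,x,0,0)$. Along $\{\mathbf r=0\}$, the metric $g$ agrees with $g_\infty+d\mathbf r^2$ to infinite order. So (6.2) gives
$$E_{u_\infty}(g)=4\pi\langle t,t\rangle\,d\boldsymbol\psi=-4\pi\,d\boldsymbol\psi\ne0 .$$
This proves (3). ∎

The constant $4\pi$ is the total flux of the Coulomb tails per unit volume. Along the sequence it is supplied by the lumps, and in the limit it is lost.

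## 7. Further Applications

### 7.1. Sharpness of the exponent

The following standard observation parallels the case $p>2$ of [4]. Theorem 6.1 shows that it fails at $p=2$ when $d\ge3$.

**Proposition 7.1.** *Let $u_j$ be smooth wave maps into a closed manifold, converging weakly to $u$ in $H^1_{\rm loc}$. If $|du_j|^2$ is locally equi-integrable, and in particular if $du_j$ is bounded in $L^p_{\rm loc}$ for some $p>2$, then $u$ is a weak wave map.*

**Proof.** Embed the target isometrically, so that the equation reads $\Box u_j=A_{bc}(u_j)\langle u_j^b,u_j^c\rangle$. For a test function $\phi$,
$$\int\phi\,\langle u_j^b-u^b,u_j^c\rangle=-\int(u_j^b-u^b)\big(\langle\phi,u_j^c\rangle+\phi\,\Box u_j^c\big)\longrightarrow0 .$$
Indeed, $u_j\to u$ boundedly and in measure, while the last factor is equi-integrable. Thus $\langle u_j^b,u_j^c\rangle\rightharpoonup\langle u^b,u^c\rangle$ in distributions, and hence weakly in $L^1_{\rm loc}$. Since $A(u_j)\to A(u)$ boundedly and in measure, we may pass to the limit in the product. ∎

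### 7.2. Discontinuity of the solution map

**Corollary 7.2.** *For the target of Theorem 6.1, there are smooth Cauchy data on $\mathbb T^3$ that converge weakly in $H^1\times L^2$ to a smooth datum, and whose solutions are global and smooth. On no time interval $[0,T]$ do these solutions converge weakly to the smooth solution of the limiting datum.*

**Proof.** The derivatives $\partial_tU_k(0)$ are bounded in $L^2$ and supported on sets whose measure tends to zero. Together with (6.1), this shows that the data of $u_j$ converge weakly to those of $u_\infty$. By (6.2), the smooth solution with the limiting data has $\psi=-2\pi t^2+O(t^3)$. The weak limit of the $u_j$ has $\psi=0$. ∎

### 7.3. Density of bad targets

**Corollary 7.3.** *There is $n_0$ such that, on every closed manifold of dimension at least $n_0$, the smooth metrics for which the conclusion of Theorem 6.1 holds are $C^0$-dense.*

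**Proof.** After a $C^0$-small change, a given metric $g'$ is flat in some ball. By Nash's theorem [17], $(N,g)$ embeds smoothly and isometrically in any ball of $\mathbb R^{n_0}$, for a suitable $n_0$.

Let $R$ be the reflection in the normal fibres of a tubular neighbourhood of $N$. The metric $\frac12(g'+R^*g')$ agrees with $g'$ along $N$. It makes $N$ totally geodesic, because $N$ is the fixed set of the isometry $R$. Interpolate between the two metrics in a thin neighbourhood of $N$, which is again a $C^0$-small change. Composing the maps of Theorem 6.1 with the embedding preserves all three of their properties. ∎

**Remark 7.4.** Our solutions are periodic in space. Lifted to Minkowski space, they have uniformly bounded local energy, so weak continuity fails in every open set. We do not construct global examples with finite total energy on $\mathbb R^3$. The metric is smooth, and we make no claim for analytic or low-dimensional targets. Theorem 6.1 also does not decide whether global weak solutions exist for every target.

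## Appendix A. Proofs of Lemmas 2.2 and 2.3

**Proof of Lemma 2.2.** For a compactly supported variation $u_\delta$ with initial velocity $\dot u$,
$$\frac d{d\delta}\Big|_{\delta=0}\frac12\int\operatorname{tr}_\eta u_\delta^*g=-\int E(g)(\dot u).$$
This gives (1). Taking $\dot u=\phi\,Y(u)$ with a test function $\phi$ gives (3).

If $u^*\alpha=0$, then $u_\delta^*\alpha=O(\delta)$, so the action of $\mathbf f\alpha^2$ is $O(\delta^2)$. If $\alpha$ is also closed, the derivative of $u_\delta^*\alpha$ at $\delta=0$ is $d(\alpha(\dot u))$, and an integration by parts completes (4).

For (2), put $h=u^*g$. The product rule gives
$$E(g)_a\,\partial_\beta u^a=\partial^\alpha h_{\alpha\beta}-\tfrac12\partial_\beta\operatorname{tr}_\eta h .$$
In (5) the tensor vanishes along $u$, so only the second term in the definition of $E$ remains. ∎

**Proof of Lemma 2.3.** Part (1) is Bogovskiĭ's theorem [3]. For (2), use (1) to write $f_i=\partial_jA_{ij}$. The torque condition says that $\int(A_{ij}-A_{ji})=0$. By (1) again,
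$$A_{ij}-A_{ji}=\partial_mC_{ijm},\qquad C_{ijm}=-C_{jim}.$$
Put $K_{ijm}=\frac12(C_{ijm}-C_{imj}-C_{jmi})$. Then $K_{ijm}$ is antisymmetric in $(j,m)$, and $K_{ijm}-K_{jim}=C_{ijm}$. Hence $A_{ij}-\partial_mK_{ijm}$ is symmetric and has divergence $f$. ∎
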